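\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\aA}{\mathcal A}
\newcommand{\aB}{\mathcal B}
\newcommand{\aC}{\mathcal C}
\newcommand{\aD}{\mathcal D}
\newcommand{\aF}{\mathcal F}
\newcommand{\aG}{\mathcal G}
\newcommand{\aI}{\mathcal I}
\newcommand{\aJ}{\mathcal J}
\newcommand{\aM}{\mathcal M}
\newcommand{\aP}{\mathcal P}
\newcommand{\aR}{\mathcal R}
\newcommand{\aU}{\mathcal U}
\newcommand{\aW}{\mathcal W}
\newcommand{\End}{\mathcal L}
\newcommand{\Cs}{\ensuremath{{\rm C}^*}}
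\newcommand{\SL}{\mathrm{SL}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Sp}{Sp}

\title{A Separable Simple \Cs-Algebra without Finite Coverings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a separable, simple, unital, infinite-dimensional \Cs-algebra all of whose finite coverings are trivial. No nontrivial finite group, unitary fusion category or Kazhdan group acts outerly on it. Moreover, we show that a metrizable compact group acts freely and irreducibly over every separable, simple, unital, infinite-dimensional \Cs-algebra if and only if it is connected.

\medskip\noindent
\emph{2020 Mathematics Subject Classification:} 46L40; 46L55; 46L85; 46L37
\end{abstract}

\section{Introduction}

Operator algebras without symmetries were first sought among von Neumann algebras. In 1973 Connes asked whether there is a ${\rm II}_1$ factor without outer automorphisms, and such factors were found by Ioana, Peterson and Popa~\cite{IPP}. Vaes \cite{V09,V08} went on to construct ${\rm II}_1$ factors with no nontrivial bimodule of finite index, which also rules out finite quantum symmetries. For separable \Cs-algebras these results have no literal analogue. A separable, simple, unital, infinite-dimensional \Cs-algebra always has nontrivial central sequences \cite{AP} (see also \cite{AK}), and its outer automorphism group is uncountable by a theorem of J.~Phillips~\cite{JPh}. The question remains whether it must have \emph{finite} outer symmetries. Classifiable algebras have many: by recent work of Kitamura~\cite{Ki}, every finite quantum group acts outerly on each of them. The asymmetric simple \Cs-algebras of N.C.~Phillips~\cite{NPh} and of Hirshberg and Phillips~\cite{HP} lack anti-automorphisms, or automorphisms with a prescribed effect on an invariant. To our knowledge, no example with torsion-free outer automorphism group has been known.

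The same question arises for noncommutative principal bundles, that is, for free actions of compact quantum groups. Schwieger and Wagner~\cite{SW} classified the free actions with a given fixed point algebra~$\aB$ by factor systems. They call a free action of a finite quantum group a \emph{finite covering} of~$\aB$, and they showed that finite coverings of generic irrational rotation algebras are cleft. Their classification does not decide whether a given base~$\aB$ carries any bundle besides the trivial ones, in which the quantum group acts on the second factor of a tensor product $\aB\otimes\aR$. In particular, it leaves open whether a separable, simple, infinite-dimensional \Cs-algebra can be simply connected, and which structure groups occur over all such algebras.

In this article we answer the first question, and the second for metrizable compact groups. We construct a separable, simple, unital, infinite-dimensional \Cs-algebra $\aB$ with a unique trace whose finite coverings are all trivial. The group $\Out(\aB)$ is torsion-free and has no nontrivial subgroup with property~(T). We also prove that every connected metrizable compact group acts freely and irreducibly over every separable, simple, unital, infinite-dimensional \Cs-algebra. Thus connectedness is exactly the condition for a compact group to occur over every base, and $\aB$ admits only the unavoidable ones.

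The algebra $\aB$ is weakly dense in a factor of Vaes, so its symmetries become trivial in the weak closure. This is far from making them trivial on $\aB$, as the uncountably many outer automorphisms show, and the main work lies in bridging this gap. We attach to each weakly trivial correspondence a nonzero finite-dimensional \emph{fiber}, whose coordinates lie in a \Cs-algebra without nontrivial projections. For a finite symmetry the coordinates generate a finite-dimensional algebra, so they are scalars, and this forces triviality. Several ingredients are borrowed. Separable simple subalgebras of a factor are obtained as in \cite{Bl,NPh}, and we use excision in the sense of~\cite{AAP}. The use of Kazhdan projections with a sequence of finite-dimensional representations goes back to S.~Wassermann~\cite{Wa} (see also \cite{HLS,JP}). Our existence proof combines the infinite products of unitaries of \cite{AP,JPh} with the factor systems of~\cite{SW}.

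The paper is arranged as follows. Section~\ref{sec:prelim} collects notation and quoted results. In Section~\ref{sec:construction} we construct $\aB$ from property~(T) and random matrices. Section~\ref{sec:fibers} introduces the fibers and shows, by Gaussian integration by parts, that they never vanish (Theorem~\ref{thm:fiber}). In Section~\ref{sec:main} we deduce the results on fusion categories, coverings and automorphisms (Theorems~\ref{thm:depth}, \ref{thm:covering} and~\ref{thm:out}). Section~\ref{sec:connected} treats connected groups (Theorem~\ref{thm:connected}). An appendix verifies a spectral gap property of the factor of Vaes.

\section{Preliminaries and notations}\label{sec:prelim}

\subsection*{\Cs-algebras and factors}

We write $M_{m,r}(\aA)$ for the $m\times r$ matrices over an algebra $\aA$, $M_r(\aA)$ for the square matrices, and $\aA^m$ for the columns. Maps on $\aA$ are applied entrywise to matrices, and elements of $\aA$ are identified with their diagonal amplifications. The normalized trace on $M_d:=M_d(\C)$ is denoted by $\tr$, and $\bar x$ is the entrywise conjugate of $x\in M_d$. All ultraproducts are norm ultraproducts.

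All ${\rm II}_1$ factors have separable predual, and $\tau$ denotes the trace. On a corner $e\aM e$ we use the normalized trace $\tau_e$ and the associated norm $\norm{\cdot}_2$.

\subsection*{Correspondences}

Let $\aB$ be a unital \Cs-algebra. A correspondence over $\aB$ that is finitely generated as a right module has the form $\gamma(1)\aB^r$, where the $^*$-homomorphism $\gamma\colon\aB\to M_r(\aB)$ gives the left action. We call it \emph{trivial} if it is isomorphic to some $\aB^m$ with the usual actions. The conjugate $\bar Y$ of a bimodule $Y$ is the conjugate vector space with $b\bar yb':=\overline{b'^*yb^*}$.

A correspondence has \emph{finite depth} if it is a direct summand of a correspondence $Y$ such that
\begin{equation}\label{eq:depth}
\begin{gathered}
Y\text{ is finitely generated as a right module, and}\\
\text{the bimodules }\bar Y\text{ and }Y\otimes_\aB Y\text{ are direct summands of }Y^N\text{ for some }N.
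\end{gathered}
\end{equation}
It is then finitely generated on both sides. An action of a unitary fusion category on $\aB$ is a unitary tensor functor into the correspondences over $\aB$, and it is \emph{outer} if it is fully faithful. All values of such a functor have finite depth. Indeed, duals are given by conjugate bimodules (see~\cite{KPW}), so we may take for $Y$ the image of the sum of all simple objects.

\subsection*{Free actions}

We follow the conventions of \cite{SW}. Let $(\aA,\aG,\alpha)$ be a free action of a compact quantum group with fixed point algebra~$\aB$. The multiplicity space $\Gamma(V)$ of a representation $(\pi,V)$ is a correspondence over $\aB$ that is finitely generated as a right module. The $\pi$-isotypic component of $\aA$ is $V\otimes\Gamma(\bar V)$, and
\begin{equation}\label{eq:fusion}
\Gamma(V)\otimes_\aB\Gamma(W)\cong\Gamma(V\otimes W)
\end{equation}
(see \cite[Sections 3 and 4]{SW}). We call the action \emph{irreducible} if $\aB'\cap\aA=\C$. We call it \emph{trivial} if $\aA=\aB\otimes\aR$ with $\aG$ acting on the second factor only.

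For a compact group $G$ we need a special case of \cite[Lemma~5.5 and Theorem~5.6]{SW}. Suppose we are given unital $^*$-homomorphisms $\gamma_\pi\colon\aB\to\End(V_\pi)\otimes\aB$ and unitaries $\omega(\pi,\rho)\in\End(V_\pi\otimes V_\rho)\otimes\aB$, natural in the representations, such that $\gamma_1=\mathrm{id}$, $\omega(1,1)=1$ and
\begin{equation}\label{eq:factor}
\begin{aligned}
\gamma_{\pi\otimes\rho}(b)\,\omega(\pi,\rho)&=\omega(\pi,\rho)\,\gamma_\rho(\gamma_\pi(b)),\\
\omega(\pi,\rho\otimes\rho')\,\omega(\rho,\rho')&=\omega(\pi\otimes\rho,\rho')\,\gamma_{\rho'}(\omega(\pi,\rho)).
\end{aligned}
\end{equation}
Such a \emph{factor system} comes from a free action of $G$ with fixed point algebra $\aB$, for which $\Gamma(V_\pi)\cong V_\pi\otimes\aB$ with left action $\gamma_\pi$.

\subsection*{Property (T)}

Throughout we put $K:=\SL_3(\Z)$ and fix irreducible unitary representations $\sigma_n\colon K\to M_{d_n}$ with $2\le d_1<d_2<\cdots$. They exist because $K$ maps onto $\SL_3(\Z/p)$ for all primes $p$. Since $K$ has property~(T), the full group algebra $\Cs(K)$ contains a \emph{Kazhdan projection}, which acts in every unitary representation as the projection onto the invariant vectors~\cite{AW}.

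\subsection*{Random matrices}

Let $(h_\mu)$ be a basis of the Hermitian $d\times d$ matrices with $\Tr(h_\mu h_\nu)=\delta_{\mu\nu}/d$. For real $\xi_\mu$ we have
\begin{equation}\label{eq:gue}
\sum_\mu h_\mu\otimes\bar h_\mu=\frac1d\sum_{\alpha,\beta}e_{\alpha\beta}\otimes e_{\alpha\beta},\qquad
\Big\lVert\sum_\mu\xi_\mu h_\mu\Big\rVert^2\le\frac1d\sum_\mu\xi_\mu^2 .
\end{equation}
A \emph{GUE matrix} is $g=\sum_\mu\xi_\mu h_\mu$ with independent standard Gaussians $\xi_\mu$. We use the following standard facts (see~\cite{AGZ}).
\begin{itemize}\itemsep=0pt
\item We have $\tr(g^2)\to1$ in probability as $d\to\infty$, and $\mathbb P(\norm g>t)\le e^{-cdt^2}$ for $t\ge t_0$, with universal constants $c,t_0>0$.
\item Every polynomial $F$ in $\xi$ satisfies $\E[\xi_\mu F]=\E[\partial_\mu F]$ and $\E|F-\E F|^2\le\E|\nabla F|^2$.
\item As $d\to\infty$, independent Haar unitaries are asymptotically free, in probability, from each other and from any norm bounded deterministic tuple with a limit distribution~\cite{Vo}.
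\end{itemize}

\section{Construction of the algebra}\label{sec:construction}

The construction works inside any factor whose small corners have a uniform spectral gap.

\begin{Definition}\label{def:full}
A ${\rm II}_1$ factor $\aM$ is called \emph{uniformly full} if there are $\ell\in\N$ and $\kappa>0$ with the following property. There exist nonzero projections $e\in\aM$ of arbitrarily small trace, each with unitaries $f_1,\dots,f_\ell\in e\aM e$ such that
\begin{equation}\label{eq:gap}
\sum_{j=1}^\ell\norm{[f_j,x]}_2^2\ge\kappa\,\norm{x-\tau_e(x)e}_2^2,\qquad x\in e\aM e .
\end{equation}
\end{Definition}

Replacing each $f_j$ by a Borel fourth root and $\kappa$ by $\kappa/16$, we always assume that
\begin{equation}\label{eq:arc}
\Sp(f_j)\subseteq\{\exp(\imath t)\mid |t|\le\pi/4\}.
\end{equation}

\begin{Example}\label{ex:vaes}
Equip $X_0:=\{1,2,\dots\}$ with the measure $\mu_0(n):=2^{-n}$. Let $\Omega$ be the invariant extension to $\Q^2\rtimes\SL_2(\Q)$ of the $2$-cocycle $\exp(2\pi\imath\det(v,v'))$ on $\Q^2$, and put
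\[
\aM:=L^\infty\big((X_0,\mu_0)^{\Q^2}\big)\rtimes_\Omega\big(\Q^2\rtimes\SL_2(\Q)\big).
\]
The measure $\mu_0$ is atomic with unequal weights. Hence, by \cite[Corollary~2.7]{V08}, $\aM$ is a ${\rm II}_1$ factor and every Hilbert $\aM$-bimodule of finite left and right dimension is a multiple of $L^2(\aM)$. We show in Lemma~\ref{lem:appendix} that $\aM$ is uniformly full.
\end{Example}

In this section and the next, $\aM$ is any uniformly full factor. We first place a sequence of matrix blocks in smaller and smaller corners of~$\aM$.

\begin{Lemma}\label{lem:B0}
There are a separable, unital, weakly dense \Cs-subalgebra $\aB_0\subseteq\aM$, projections $1=q_1\ge q_2\ge\cdots$ in $\aB_0$ with $\tau(q_n)\to0$, and subalgebras $\aD_n\cong M_{d_n}$ of $\aB_0$ with units $z_n\le q_n-q_{n+1}$, such that the following assertions hold:
\begin{enumerate}\itemsep=0pt
\item[$1.$] The factor $\aP_n:=\aD_n'\cap z_n\aM z_n$ contains unitaries $f_{n,1},\dots,f_{n,\ell}$ that lie in $\aB_0$ and satisfy \eqref{eq:gap} and \eqref{eq:arc}, with $\aP_n$ in place of $e\aM e$.
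\item[$2.$] For every $y\in\aB_0$ the distance from $q_nyq_n$ to $\C q_n$ tends to zero.
\item[$3.$] For every finite set $F\subseteq\aB_0$ and $\varepsilon>0$ there is a convex combination $T$ of conjugations by unitaries of $\aB_0$ with $\norm{T(y)-\tau(y)}<\varepsilon$ for all $y\in F$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We construct countable unital $^*$-subalgebras $S_1\subseteq S_2\subseteq\cdots$ over $\Q(\imath)$, each with an enumeration, starting from a weakly dense $S_1$. Suppose $S_n$ and $q_n\neq0$ are given, and let $F_n$ consist of the first $n$ elements of each of $S_1,\dots,S_n$.

Take $e$ as in Definition~\ref{def:full} with $d_n\tau(e)<\tau(q_n)$. Choose $\aD_n\subseteq q_n\aM q_n$ with minimal projections equivalent to $e$. Then $\aP_n\cong e\aM e$, which provides the $f_{n,j}$. Next choose a nonzero projection $q_{n+1}\le q_n-z_n$ of trace less than $1/n$ that compresses each element of $F_n$ to within $1/n$ of a scalar. To find it, go through the real and imaginary parts of these elements, each time passing to a spectral projection of the current compression for a short interval. By Dixmier's theorem, finitely many unitaries of $\aM$ average all elements of $F_n$ to within $1/n$ of their traces. Let $S_{n+1}$ be generated by $S_n$, these unitaries, $q_{n+1}$, the $f_{n,j}$, and matrix units of $\aD_n$. The norm closure $\aB_0$ of $S:=\bigcup_nS_n$ has the required properties.
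\end{proof}

We keep the countable dense set $S\subseteq\aB_0$ and identify $\aD_n$ with $M_{d_n}$ by matrix units $e^n_{\alpha\beta}$. Let $v_{n,j}\in\aD_n$, $1\le j\le\ell$, be unitaries, and let $g_{n,i}\in\aD_n$, $i\in\N$, be self-adjoint with $\sup_n\norm{g_{n,i}}<\infty$. They will be chosen at random below. The strongly convergent sums
\begin{equation}\label{eq:generators}
\sigma(k):=1+\sum_n(\sigma_n(k)-z_n),\qquad
u_j:=1+\sum_n(v_{n,j}f_{n,j}-z_n),\qquad
a_i:=\sum_ng_{n,i}
\end{equation}
define a unitary representation $\sigma$ of $K$, unitaries $u_j$, and self-adjoint elements $a_i$ of $\aM$. Let $\aC$ be the \Cs-algebra they generate, and put
\[
\aB:=\Cs(\aB_0,\aC)\subseteq\aM .
\]
Every $c\in\aC$ commutes with $q_n$ and satisfies $(1-q_n)c\in\aB_0$.

\begin{Lemma}\label{lem:simple}
The algebra $\aB$ is separable and simple, and $\tau$ is its only tracial state. For every $b\in\aB$ and $\varepsilon>0$ there is $c\in\aC$ with $\norm{q_n(b-c)q_n}<\varepsilon$ for all large $n$.
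\end{Lemma}

\begin{proof}
1.~For $c,c'\in\aC$ and $y\in\aB_0$ we have
\[
cyc'=cq_nyq_nc'+c(1-q_n)yc'+cq_ny(1-q_n)c'.
\]
The last two terms lie in $\aB_0\aC$ and $\aC\aB_0$. For large $n$ the first is close to a multiple of $q_ncc'$. Hence the closed linear span of $\aB_0\aC\aB_0$ is an algebra, and so it equals $\aB$.

2.~It now suffices to prove the last assertion for $b=ycy'$ with $y,y'\in\aB_0$ and $c\in\aC$. For $n\ge m$ we have
\[
q_nbq_n=q_n(q_myq_m)c(q_my'q_m)q_n+q_n\big(y(1-q_m)cy'\big)q_n .
\]
If $m$ is large, the first term is close to a multiple of $q_nc$. If $n$ is then large, the second is close to a multiple of $q_n$. Since the $q_n$ decrease, an estimate for one $n$ persists for all larger $n$.

3.~Let $b=\sum_ly_lc_ly_l'$ be a finite sum of such products. Then $b=b_0+\sum_ly_lq_nc_ly_l'$ with $b_0\in\aB_0$. For an average $T$ of unitary conjugations the Schwarz inequality gives
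\[
\norm{T(y_lq_nc_ly_l')}\le\norm{T(y_lq_ny_l^*)}^{1/2}\norm{c_ly_l'} .
\]
Take $n$ large and apply Lemma~\ref{lem:B0}(3) to $b_0$ and the elements $y_lq_ny_l^*$. Then $T(b)$ is as close to $\tau(b)$ as we wish. By density every element of $\aB$ can be averaged to its trace in this way. As $\tau$ is faithful, $\aB$ is simple and has a unique tracial state.
\end{proof}

The central objects of our argument are the projections
\[
p_n:=\frac1{d_n}\sum_{\alpha,\beta}e^n_{\alpha\beta}\otimes e_{\alpha\beta}\in\aB\otimes M_{d_n}.
\]
They satisfy $(1\otimes\bar x)p_n=x^*p_n$ for $x\in\aD_n$. In particular,
\begin{equation}\label{eq:flip}
(1\otimes\bar\sigma_n(k))p_n=\sigma(k)^*p_n,\qquad p_n(a_i\otimes\bar g_{n,i})p_n=\tr(g_{n,i}^2)\,p_n .
\end{equation}
By Schur's lemma, $p_n$ is the projection onto the invariant vectors of $\sigma\otimes\bar\sigma_n$. Approximating the Kazhdan projection, we find finitely supported functions $c_\nu\colon K\to\C$ with
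\begin{equation}\label{eq:kazhdan}
\lim_{\nu\to\infty}\ \sup_n\Big\lVert p_n-\sum_kc_\nu(k)\,\sigma(k)\otimes\bar\sigma_n(k)\Big\rVert=0 .
\end{equation}

Some notation is needed to say how $v_{n,j}$ and $g_{n,i}$ are chosen. Let $w$ be a formal monomial in the letters $\sigma(k)$, $u_j^{\pm1}$, $a_i$. We write $w_n\in\aD_n$ for the same monomial in $\sigma_n(k)$, $v_{n,j}^{\pm1}$, $g_{n,i}$. We write $[w]$ for the element of the free group $\mathbb F_\ell$ obtained by deleting all letters except the $u_j^{\pm1}$.

Let $\aW$ be the countable set of formal polynomials over $\Q(\imath)$ in these letters and the elements of~$S$. Their values are dense in $\aB$. A \emph{test} consists of numbers $r,i\in\N$, an element $w\in M_r(\aW)$, and a finitely supported map $t\colon K\to M_r(\aW)$ in whose values the letter $a_i$ does not occur. Given a test, we put
\[
T_n:=\sum_kt(k)\otimes\bar\sigma_n(k)\in M_r(\aM)\otimes M_{d_n}.
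\]
Let $Q_n$ be the spectral projection of $T_n^*T_n$ for $(1/2,\infty)$. Let $\psi_n:=\tau(Q_n\,\cdot\,)/\tau(Q_n)$, where $\tau$ is the trace of $M_r(\aM)\otimes M_{d_n}$, and let $\psi_n:=0$ if $Q_n=0$. Write $w$ as a sum of monomials with scalar matrix coefficients. Each occurrence of the letter $a_i$ factors one of the summands as $w'a_iw''$. Summing over all occurrences, we put
\[
Z_n:=\psi_n(w\otimes\bar g_{n,i})-\sum\psi_n(w'p_nw'').
\]

\begin{Lemma}\label{lem:random}
There are a choice of the $v_{n,j}$ and $g_{n,i}$, a constant $R\ge1$, and a free ultrafilter $\aU$ on $\N$ such that the following assertions hold:
\begin{enumerate}\itemsep=0pt
\item[$1.$] We have $\lim_\aU\tr(g_{n,i}^2)=1$ for all $i$, and $\norm{a_i}\le R$ for infinitely many $i$.
\item[$2.$] We have $\lim_\aU\tr(w_n)=0$ for every monomial $w$ in $\sigma(k)$, $u_j^{\pm1}$, $a_i$ with $[w]\ne1$.
\item[$3.$] We have $\lim_\aU Z_n=0$ for every test.
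\end{enumerate}
\end{Lemma}

\begin{proof}
Let the $v_{n,j}$ be Haar unitaries and the $g_{n,i}$ be GUE matrices, all independent. We show that each of the countably many asserted limits holds in probability as $n\to\infty$. They then all hold almost surely along one subsequence, and we take for $\aU$ a free ultrafilter concentrated on it.

1.~The limit is one of the standard facts above. Since $d_n\ge n$, the tail bound shows that $\norm{a_i}=\sup_n\norm{g_{n,i}}$ has finite moments of all orders. These norms are independent and identically distributed. For large $R$, therefore, almost surely infinitely many of them are at most $R$.

2.~Condition on the GUE matrices. Every subsequence has a further subsequence along which the matrices $\sigma_n(k)$, $g_{n,i}$ occurring in $w_n$ converge in distribution, say to elements of a tracial algebra~$\mathcal N$. Along it, $\tr(w_n)$ converges in probability to the trace of the corresponding monomial in $\mathcal N*L(\mathbb F_\ell)$. This algebra is the crossed product by $\mathbb F_\ell$ of the free product of the conjugates of~$\mathcal N$. The monomial has degree $[w]\ne1$ in the crossed product, so its trace is zero.

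3.~Condition on all matrices except $g_{n,i}=\sum_\mu\xi_\mu h_\mu$. This fixes $\psi_n$, because $a_i$ does not occur in~$t$. Integration by parts and \eqref{eq:gue} give
\[
\E\,\psi_n(w\otimes\bar g_{n,i})=\sum\sum_\mu\E\,\psi_n(w'h_\mu w''\otimes\bar h_\mu)=\sum\E\,\psi_n(w'p_nw'').
\]
Thus $Z_n$ is a polynomial in $\xi$ with conditional mean zero. Since $\norm{\psi_n}\le1$ and $\norm{p_n}=1$, its derivative in the direction of a Hermitian matrix $h$ is at most $\Theta\norm h$ in modulus. Here $\Theta$ is a polynomial in finitely many of the norms $\norm{a_1},\norm{a_2},\dots$ and does not depend on $n$. By \eqref{eq:gue} we get $|\nabla Z_n|^2\le2\Theta^2/d_n$. The Poincar\'e inequality, integrated over the remaining matrices, yields $\E|Z_n|^2\le2\,\E[\Theta^2]/d_n\to0$.
\end{proof}

From now on we fix such a choice. This completes the definition of $\aB$.

\begin{Remark}
The algebra $\aB$ is not exact, by the argument of \cite{Wa}. The sequence $(p_n)$ lies in $\aB\otimes_{\min}\prod_nM_{d_n}$ by \eqref{eq:kazhdan}. All its slices by states of $\aB$ are null sequences, but $\norm{p_n}=1$ for all~$n$.
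\end{Remark}

\section{Fibers of correspondences}\label{sec:fibers}

We now look at $\aM$ through the blocks $\aD_n$. Consider the unital completely positive maps
\[
\Phi_n\colon\aM\to\aP_n,\qquad\Phi_n(x):=\frac1{d_n}\sum_{\alpha,\beta}e^n_{\alpha\beta}\,x\,e^n_{\beta\alpha}.
\]
Thus $\Phi_n$ compresses to $z_n\aM z_n=\aD_n\otimes\aP_n$ and applies $\tr\otimes\,\mathrm{id}$. We have
\begin{equation}\label{eq:compress}
p_nxp_n=\Phi_n(x)p_n\quad(x\in\aM),\qquad\norm{yp_n}=\norm y\quad(y\in\aP_n).
\end{equation}
Let $\aP:=\prod_\aU\aP_n$, and let $\Phi\colon\aM\to\aP$ be the map induced by the $\Phi_n$. The normalized traces $\tau_n$ of the $\aP_n$ define a tracial state $\tau_\aU$ on $\aP$. We put $f_j:=(f_{n,j})_n\in\aP$.

\begin{Lemma}\label{lem:Phi}
The following assertions hold:
\begin{enumerate}\itemsep=0pt
\item[$1.$] $\Phi(\aB)=\C$.
\item[$2.$] $\Phi(u_jxu_j^*)=f_j\Phi(x)f_j^*$ for all $x\in\aM$.
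\item[$3.$] $\Phi(x)\Phi(x')=\lim_\nu\sum_kc_\nu(k)\,\Phi\big(x\sigma(k)x'\sigma(k)^*\big)$ in norm for all $x,x'\in\aM$.
\end{enumerate}
\end{Lemma}

\begin{proof}
1.~Since $z_n\le q_n$, Lemma~\ref{lem:simple} reduces the assertion to monomials $w$ in the generators of $\aC$. The $f_{n,j}$ commute with $\aD_n$, so $\Phi_n(w)=\tr(w_n)\,[w](f_{n,1},\dots,f_{n,\ell})$. This is a scalar if $[w]=1$. Otherwise it tends to zero along $\aU$ by Lemma~\ref{lem:random}(2).

2.~The unitary $u_j$ commutes with $z_n$, and $u_jz_n=v_{n,j}\otimes f_{n,j}$ in $\aD_n\otimes\aP_n$.

3.~By \eqref{eq:compress} we have $\Phi_n(x)\Phi_n(x')p_n=p_nxp_nx'p_n$. Replace the middle projection by the sum in~\eqref{eq:kazhdan}. By \eqref{eq:flip} the result is $\sum_kc_\nu(k)\,p_nx\sigma(k)x'\sigma(k)^*p_n$, and the error tends to zero uniformly in~$n$. Now apply \eqref{eq:compress} again.
\end{proof}

The coordinates of our fibers will lie in the \Cs-algebra
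\[
\aF:=\{f_1,\dots,f_\ell\}'\cap\aP .
\]
The spectral gap makes this algebra connected in a strong sense (cf.~\cite[Proposition~2.7]{DP}).

\begin{Lemma}\label{lem:F}
The trace $\tau_\aU$ is a character on $\aF$. Its kernel $\aJ$ contains no nonzero \Cs-subalgebra with compact primitive ideal space. In particular, $0$ and $1$ are the only projections in $\aF$.
\end{Lemma}

\begin{proof}
For $(x_n)\in\aF$ inequality \eqref{eq:gap} gives $\lim_\aU\norm{x_n-\tau_n(x_n)}_2=0$. Hence $\tau_\aU$ is multiplicative on $\aF$.

Suppose that $0\ne\aI\subseteq\aJ$ has compact primitive ideal space. By compactness there is a positive $a\in\aI$ of norm greater than $2$ in every irreducible representation of $\aI$. Then $(a-2)_+$ is nonzero and full in $\aI$. So there are $x_l,y_l\in\aI$ with
\[
\Big\lVert\min(a,1)-\sum_{l=1}^mx_l(a-2)_+y_l\Big\rVert<1 .
\]
Represent $a$ by positive elements $a_{(n)}\in\aP_n$. Let $r_n$ and $r_n'$ be their spectral projections for $[1,\infty)$ and $(2,\infty)$. For $\aU$-almost all $n$ we have $r_n'\neq0$, and the compression by $r_n$ of a representative of the sum is invertible in $r_n\aP_nr_n$. Comparing supports gives $\tau_n(r_n)\le m\,\tau_n(r_n')$. Moreover, $\tau_n(r_n)\le\tau_n(a_{(n)})\to0$ along $\aU$.

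Put $h_n:=\min((a_{(n)}-1)_+,1)$, so that $r_n'\le h_n\le r_n$. The commutator $[f_{n,j},h_n]$ tends to zero in norm along $\aU$, and its support has trace at most $2\tau_n(r_n)$. Therefore
\[
\norm{[f_{n,j},h_n]}_2^2=o(\tau_n(r_n)),\qquad\text{whereas}\qquad
\norm{h_n-\tau_n(h_n)}_2^2\ge\tau_n(r_n)\big(1/m-\tau_n(r_n)\big).
\]
This contradicts \eqref{eq:gap}. Finally, for a projection $p\in\aF$ one of $\C p$ and $\C(1-p)$ lies in $\aJ$.
\end{proof}

The next lemma is the key step. It says that no homomorphism can move the projections $p_n$ away from themselves. The idea is that $\gamma(p_n)$ is determined, up to a small error, by finitely many generators, so that it can be tested against a Gaussian generator that has not been used.

\begin{Lemma}\label{lem:key}
For every nonzero $^*$-homomorphism $\gamma\colon\aB\to M_r(\aB)$ there is $y\in M_r(\aB)$ with $\lim_\aU\norm{\gamma(p_n)yp_n}>0$.
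\end{Lemma}

\begin{proof}
Suppose that the limit vanishes for all $y$, and put $\varepsilon:=1/(100R^2)$.

1.~By \eqref{eq:kazhdan} there is a finitely supported $t\colon K\to M_r(\aW)$ whose associated elements $T_n$ satisfy $\norm{T_n-\gamma(p_n)}\le\varepsilon$ for all $n$. Choose $i$ such that $\norm{a_i}\le R$ and $a_i$ does not occur in $t$. Then choose $w\in M_r(\aW)$ with $\norm{w-\gamma(a_i)}\le\varepsilon/R$. These data form a test. We have $\norm{T_n^*T_n-\gamma(p_n)}\le3\varepsilon$, and hence
\begin{equation}\label{eq:close}
\norm{Q_n-\gamma(p_n)}\le6\varepsilon .
\end{equation}
As $\aB$ is simple, $\gamma(p_n)\ne0$. So $Q_n\neq0$, and $\psi_n$ is a state supported on $Q_n$.

2.~The spectra of the $T_n^*T_n$ avoid $(3\varepsilon,1-3\varepsilon)$. Thus $Q_n$ can be approximated, uniformly in~$n$, by fixed polynomials in $T_n^*T_n$. These have the form $\sum_ky_k\otimes\bar\sigma_n(k)$ with $y_k\in M_r(\aB)$ independent of $n$. For $y\in M_r(\aB)$, equation \eqref{eq:flip} gives
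\[
\gamma(p_n)(y_k\otimes\bar\sigma_n(k))yp_n=\gamma(p_n)\,y_ky\sigma(k)^*\,p_n .
\]
Our assumption therefore implies $\lim_\aU\norm{\gamma(p_n)Q_nyp_n}=0$. By \eqref{eq:close} we have
\[
(1-6\varepsilon)\norm{Q_nyp_n}\le\norm{\gamma(p_n)Q_nyp_n}.
\]
Hence $\lim_\aU\psi_n(w'p_nw'')=0$ for all $w',w''$, and Lemma~\ref{lem:random}(3) yields $\lim_\aU\psi_n(w\otimes\bar g_{n,i})=0$.

3.~Put $\lambda_n:=\tr(g_{n,i}^2)$ and $x_n:=\gamma(a_i)\otimes\bar g_{n,i}-\lambda_n$. Then $\norm{x_n}\le2R^2$, and $\gamma(p_n)x_n\gamma(p_n)=0$ by~\eqref{eq:flip}. From \eqref{eq:close} we obtain $\norm{Q_nx_nQ_n}\le24\varepsilon R^2$, so that
\[
|\psi_n(w\otimes\bar g_{n,i})-\lambda_n|\le\varepsilon+24\varepsilon R^2\le1/4 .
\]
Since $\lim_\aU\lambda_n=1$, this contradicts step~2.
\end{proof}

\begin{Definition}\label{def:weak}
Let $s\in M_{m,r}(\aM)$, $m\ge1$, satisfy $ss^*=1$ and $s^*bs\in M_r(\aB)$ for all $b\in\aB$. We call
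\[
X:=s\aB^r\subseteq\aM^m
\]
a \emph{weakly trivial} correspondence, and $\Phi(X)\subseteq\aP^m$ its \emph{fiber}.
\end{Definition}

Here $\gamma(b):=s^*bs$ is a $^*$-homomorphism with $bs=s\gamma(b)$. So $X$ is a norm closed $\aB$-subbimodule of $\aM^m$. With the $\aB$-valued inner product $x^*x'$ it is isomorphic to $\gamma(1)\aB^r$.

\begin{Theorem}\label{thm:fiber}
For every weakly trivial correspondence $X\subseteq\aM^m$ the following assertions hold:
\begin{enumerate}\itemsep=0pt
\item[$1.$] The fiber $\Phi(X)$ is a Hilbert space with inner product $\eta^*\eta'\in\C$, and $1\le\dim\Phi(X)\le m$.
\item[$2.$] $\Phi(X)\subseteq\aF^m$.
\item[$3.$] Every scalar vector $\xi\in\C^m$ that lies in $\Phi(X)$ also lies in $X$.
\end{enumerate}
\end{Theorem}

\begin{proof}
1.~For $x,x'\in X$ we have $x^*\sigma(k)x'\sigma(k)^*\in\aB$. Lemma~\ref{lem:Phi} thus shows that $\Phi(x)^*\Phi(x')$ is a scalar. An orthonormal family of $m'$ vectors of $\Phi(X)$ forms an isometry in $M_{m,m'}(\aP)$, and applying the trace gives $m'\le m$. For $\gamma(b)=s^*bs$ and $y\in M_r(\aB)$ we have
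\[
\gamma(p_n)yp_n=s^*p_n(sy)p_n=s^*\Phi_n(sy)p_n .
\]
The columns of $sy$ lie in $X$, so $\Phi(X)\ne0$ by Lemma~\ref{lem:key}.

2.~By Lemma~\ref{lem:Phi}(2), the map $\eta\mapsto f_j\eta f_j^*$ is a unitary operator on $\Phi(X)$. Let $\eta$ be a unit eigenvector with eigenvalue $\lambda$. The isometry $\eta$ satisfies $f_j\eta=\eta\,\lambda f_j$, and hence $\lambda\Sp(f_j)\subseteq\Sp(f_j)$. By \eqref{eq:arc} this forces $\lambda=1$. So the operator is the identity.

3.~Let $\xi=\Phi(x)$ and $\varepsilon>0$, and choose $n$ with $\norm{\Phi_n(x)-\xi z_n}<\varepsilon$. Since $\aD_n\subseteq\aB$, we have $\Phi_n(x)\in X$. Since $\aB$ is simple, there are finitely many $y_l\in z_n\aB$ with $\sum_ly_l^*y_l=1$. The element $\sum_ly_l^*\Phi_n(x)y_l$ of $X$ is within $\varepsilon$ of $\xi$, and $X$ is closed.
\end{proof}

\section{Coverings and outer automorphisms}\label{sec:main}

In this section $\aM$ is the factor of Example~\ref{ex:vaes}, and $\aB\subseteq\aM$ is the algebra constructed above.

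\begin{Lemma}\label{lem:weak}
Every nonzero correspondence over $\aB$ that is finitely generated on both sides is isomorphic to a weakly trivial one. For a weakly trivial $X\subseteq\aM^m$, every $\aB$-bimodule map $X\to\aM$ is a linear combination of the $m$ coordinate maps.
\end{Lemma}

\begin{proof}
1.~Write the correspondence as $\gamma(1)\aB^r$. Since $\aB$ has a unique trace, $\gamma$ extends to a normal homomorphism $\aM\to M_r(\aM)$. The $\aM$-bimodule $\gamma(1)L^2(\aM)^r$ contains $\gamma(1)\aB^r$ as a dense subspace, so it has finite left and right dimension. It is therefore isomorphic to some $L^2(\aM)^m$. The isomorphism is given by a matrix $s\in M_{m,r}(\aM)$ with $ss^*=1$ and $s^*bs=\gamma(b)$.

2.~A right module map $\phi\colon s\aB^r\to\aM$ has the form $\phi(sy)=ty$ with $t\in M_{1,r}(\aM)$. Since $s^*s\in M_r(\aB)$, we have $t=ts^*s$. So $\phi(x)=\zeta x$ with $\zeta:=ts^*$. Left linearity gives $(b\zeta-\zeta b)s=0$ for all $b\in\aB$. Hence the entries of $\zeta$ lie in $\aB'\cap\aM=\C$.
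\end{proof}

\begin{Theorem}\label{thm:depth}
Every correspondence of finite depth over $\aB$ is trivial. In particular, no nontrivial unitary fusion category acts outerly on $\aB$.
\end{Theorem}

\begin{proof}
1.~Let $Y\neq0$ satisfy \eqref{eq:depth}, and let $L\subseteq\aM$ be the linear span of the images of all bimodule maps $Y\to\aM$. This is a $\aB$-subbimodule of $\aM$. By Lemma~\ref{lem:weak} and Theorem~\ref{thm:fiber}, $\Phi(L)$ is a finite-dimensional subspace of $\aF$.

If $\phi,\phi'\colon Y\to\aM$ are bimodule maps, then so are $y\otimes y'\mapsto\phi(y)\phi'(y')$ on $Y\otimes_\aB Y$ and $\bar y\mapsto\phi(y)^*$ on $\bar Y$. By \eqref{eq:depth} their images lie in $L$. So $L$ is a $^*$-algebra, and by Lemma~\ref{lem:Phi}(3) the same holds for $\Phi(L)$. A finite-dimensional \Cs-algebra is spanned by its projections, so Lemma~\ref{lem:F} gives $\Phi(L)\subseteq\C$.

2.~We show by induction on $m$ that every weakly trivial $X=s\aB^r\subseteq L^m$ equals $\aB^m$. By step~1 the fiber $\Phi(X)$ consists of scalar vectors. By Theorem~\ref{thm:fiber} it is nonzero, and $X$ contains a scalar unit vector. After a unitary change of basis in $\C^m$ we may assume that this is the last basis vector. Taking inner products with it shows that the last row of $s$ has entries in $\aB$. If $m=1$, this means $X=\aB$. Otherwise the first $m-1$ rows of $s$ define a weakly trivial $X'\subseteq L^{m-1}$ with $X=X'\oplus\aB$, and the induction hypothesis applies.

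By Lemma~\ref{lem:weak} every nonzero direct summand of $Y$ is isomorphic to a weakly trivial correspondence. Its coordinates lie in $L$ by the definition of $L$. Hence it is trivial.
\end{proof}

We arrive at our main result.

\begin{Theorem}\label{thm:covering}
The \Cs-algebra $\aB$ is separable, simple, unital and infinite-dimensional, it has a unique tracial state, and all its finite coverings are trivial. That is, every free action $(\aA,\aG,\alpha)$ of a finite quantum group with fixed point algebra $\aB$ satisfies $\aA=\aB\otimes\aR$, where $\aR=\aB'\cap\aA$ is finite-dimensional and $\aG$ acts on $\aR$ only.
\end{Theorem}

\begin{proof}
The first assertions follow from Lemma~\ref{lem:simple} and weak density in $\aM$. As a correspondence, $\aA$ is the finite direct sum of its isotypic components, and each $\Gamma(V)$ with $V$ irreducible occurs in it. The involution identifies the conjugate bimodule of $\aA$ with $\aA$. Together with \eqref{eq:fusion}, this shows that $\aA$ satisfies \eqref{eq:depth}. By Theorem~\ref{thm:depth} we have $\aA\cong\aB^m$ as a bimodule. Under this isomorphism $\aR$ corresponds to $\C^m$, so the multiplication map $\aB\otimes\aR\to\aA$ is a $^*$-isomorphism. Since $\alpha$ fixes~$\aB$, it leaves $\aR$ invariant.
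\end{proof}

For automorphisms the fibers give a faithful representation of the whole group $\Out(\aB)$. For a discrete group $\Lambda$ we denote by $I(\Lambda)\subseteq\Cs(\Lambda)$ the kernel of the trivial representation.

\begin{Theorem}\label{thm:out}
The group $\Out(\aB)$ embeds into the group of unitaries in $1+\aJ$. If $I(\Lambda)$ has compact primitive ideal space, then every homomorphism $\Lambda\to\Out(\aB)$ is trivial. In particular, $\Out(\aB)$ is torsion-free, and every action on $\aB$ of a discrete group with property~{\rm (T)} is by inner automorphisms.
\end{Theorem}

\begin{proof}
1.~An automorphism $\theta$ of $\aB$ preserves $\tau$, so it extends to $\aM$. By Example~\ref{ex:vaes} it is implemented by a unitary $u\in\aM$. The weakly trivial correspondence $u\aB=\aB u$ depends only on the class of $\theta$ in $\Out(\aB)$. By Theorem~\ref{thm:fiber} its fiber is spanned by an isometry $\eta_\theta\in\aF$. By Lemma~\ref{lem:F} this isometry is unitary, and we normalize it by $\tau_\aU(\eta_\theta)=1$. Lemma~\ref{lem:Phi}(3) gives $\Phi(u\aB)\Phi(u'\aB)\subseteq\Phi(uu'\aB)$. Hence $\theta\mapsto\eta_\theta$ is a homomorphism. If $\eta_\theta=1$, then $1\in u\aB$ by Theorem~\ref{thm:fiber}(3), so $u\in\aB$ and $\theta$ is inner.

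2.~A homomorphism $\Lambda\to\Out(\aB)$ thus induces a $^*$-homomorphism $\Cs(\Lambda)\to\aF$ that maps $I(\Lambda)$ into $\aJ$. If $I(\Lambda)$ has compact primitive ideal space, then so does its image, which is zero by Lemma~\ref{lem:F}. If $\Lambda$ has property~(T), for instance if it is finite, then $I(\Lambda)$ is unital and the hypothesis holds.
\end{proof}

\begin{Example}
The theorem also excludes some torsion-free amenable groups. For the Hantzsche--Wendt group $\Lambda$, the fundamental group of a closed flat $3$-manifold, $I(\Lambda)$ has compact primitive ideal space by \cite[Lemma~2.10 and Section~3]{DP}. So $\Lambda$ acts on $\aB$ only by inner automorphisms.
\end{Example}

\begin{Remark}
In the proof of Theorem~\ref{thm:out} the rigidity of $\aM$ served only to find $u$. Hence every uniformly full factor $\aM$ has a weakly dense, separable, simple, monotracial \Cs-subalgebra $\aB$ for which the kernel of $\Out(\aB)\to\Out(\aM)$ has no nontrivial subgroup with property~(T).
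\end{Remark}

\section{Free actions of connected groups}\label{sec:connected}

We finally show that connected structure groups cannot be excluded by any choice of the base. The required factor systems will be limits of factor systems of the trivial action.

\begin{Lemma}\label{lem:existence}
Let $\aB$ be any separable, simple, unital, infinite-dimensional \Cs-algebra, and let $G$ be a connected metrizable compact group. Then $G$ has a free irreducible action with fixed point algebra $\aB$.
\end{Lemma}

\begin{proof}
1.~The one-parameter subgroups of $G$ generate a dense subgroup (see \cite[Chapter~9]{HM}), and countably many of them suffice. Running out and back along ever shorter initial segments of these, we obtain a continuous path $c\colon[0,1]\to G$ with $c(0)=1$ whose image generates a dense subgroup. Let $(\pi,V)$ be a nontrivial irreducible representation. Finitely many of the operators $t^{1/2}(\pi(c(t))-1)$ have no common kernel, so they generate $\End(V)$ as a left ideal. Hence there is $\delta_\pi>0$ with
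\begin{equation}\label{eq:path}
\sup_t\,t^{1/2}\norm{(\pi(c(t))-1)\zeta}\ge\delta_\pi\norm\zeta,\qquad\zeta\in V\otimes\aB .
\end{equation}

2.~By \cite[Theorem~1.3]{AK}, applied to a Powers factor, the central sequence algebra of $\aB$ has a factor of type~III as a subquotient. Contractions of square zero lift from quotients (see~\cite{Lo}). So the central sequence algebra contains an element $y$ with $\Sp(yy^*)=[0,1]$ that is represented by a sequence of contractions of square zero.

Put $U(\pi):=(\pi\circ c)(yy^*)$, using functional calculus entrywise. Since $\aB$ is simple, $\aB$ and $yy^*$ generate a copy of $C([0,1],\aB)$. So \eqref{eq:path} gives, for nontrivial irreducible $\pi$,
\begin{equation}\label{eq:lower}
\norm{(U(\pi)-1)y\zeta}=\norm{(U(\pi)-1)\zeta\,(yy^*)^{1/2}}\ge\delta_\pi\norm\zeta,\qquad\zeta\in V\otimes\aB .
\end{equation}

3.~We choose terms $y_1,y_2,\dots$ of the representing sequence inductively, and put
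\[
U_n(\pi):=(\pi\circ c)(y_ny_n^*),\qquad W_n(\pi):=U_1(\pi)\cdots U_n(\pi),\qquad W_0(\pi):=1 .
\]
Enumerate the irreducible representations, and fix dense sequences in $\aB$ and in each $V_\pi\otimes\aB$. By centrality and \eqref{eq:lower} we can choose $y_n$ such that the following hold whenever $\pi,\rho$, $b$ and $\zeta$ are among the first $n$ members of their lists:
\begin{enumerate}\itemsep=0pt
\item[(i)] The commutators $[y_n,b]$, $[y_n,W_{n-1}(\pi)]$, $[U_n(\pi),b]$, $[U_n(\pi),y_l]$ for $l<n$, and $[U_n(\rho)_{23},W_{n-1}(\pi)_{13}]$ have norm at most $2^{-n}$.
\item[(ii)] If $\pi$ is nontrivial, then $\norm{(U_n(\pi)-1)y_nW_{n-1}(\pi)^*\zeta}\ge\delta_\pi\norm\zeta-2^{-n}$.
\end{enumerate}
The leg numbers refer to $\End(V_\pi)\otimes\End(V_\rho)\otimes\aB$. For each $n$ the formulas
\[
\gamma^n_\pi(b):=W_n(\pi)\,b\,W_n(\pi)^*,\qquad
\omega^n(\pi,\rho):=W_n(\pi\otimes\rho)\,W_n(\pi)_{13}^*\,W_n(\rho)_{23}^*
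\]
define a factor system. The unitaries $U_n(\pi)_{13}$ and $U_n(\rho)_{23}$ commute, and their product is $U_n(\pi\otimes\rho)$. Therefore
\begin{gather*}
\norm{\gamma^n_\pi(b)-\gamma^{n-1}_\pi(b)}=\norm{[U_n(\pi),b]},\\
\norm{\omega^n(\pi,\rho)-\omega^{n-1}(\pi,\rho)}=\norm{[U_n(\rho)_{23},W_{n-1}(\pi)_{13}]}.
\end{gather*}
By (i) these factor systems converge pointwise in norm. The equations \eqref{eq:factor} pass to the limit $(\gamma,\omega)$. We obtain a free action of $G$ on a \Cs-algebra $\aA$ with fixed point algebra $\aB$.

4.~Suppose that $\aB'\cap\aA\neq\C$. This algebra is $G$-invariant with fixed point algebra $\C$, so it has a nonzero isotypic component for some nontrivial representation. Hence there are a nontrivial irreducible $(\pi,V)$ and $0\ne\xi\in V\otimes\aB$ with $\gamma_\pi(b)\xi=\xi b$ for all $b\in\aB$. We drop $\pi$ from the notation. Since $y_n^2=0$ and $c(0)=1$, we have $y_nU_n^*=y_n$. So (i) gives
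\[
\gamma(y_n)=W_{n-1}U_ny_nW_{n-1}^*+o(1),\qquad W_{n-1}^*\xi y_n=y_nW_{n-1}^*\xi+o(1).
\]
It follows that
\[
0=W_{n-1}^*\big(\gamma(y_n)\xi-\xi y_n\big)=(U_n-1)y_nW_{n-1}^*\xi+o(1).
\]
By (ii) and density, the lower limit of the norm of the right hand side is at least $\delta_\pi\norm\xi>0$. This is a contradiction.
\end{proof}

\begin{Theorem}\label{thm:connected}
For a metrizable compact group $G$ the following statements are equivalent:
\begin{enumerate}\itemsep=0pt
\item[$(a)$] The group $G$ is connected.
\item[$(b)$] Every separable, simple, unital, infinite-dimensional \Cs-algebra is the fixed point algebra of a free irreducible action of $G$.
\item[$(c)$] The algebra $\aB$ of Theorem~{\rm\ref{thm:covering}} is the fixed point algebra of a free irreducible action of $G$.
\end{enumerate}
\end{Theorem}

\begin{proof}
Lemma~\ref{lem:existence} shows that (a) implies (b), and (c) is a special case of (b). Let $G$ act on $\aA$ as in~(c), and let $N$ be an open normal subgroup. The action of $G/N$ on $\aA^N$ is free, since its multiplicity spaces are among those of $\aA$. It is thus a finite covering of $\aB$ with $\aB'\cap\aA^N=\C$. Theorem~\ref{thm:covering} gives $\aA^N=\aB$. All multiplicity spaces of a free action are nonzero, so $G/N$ is trivial. A compact group without proper open normal subgroups is connected.
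\end{proof}

\appendix
\section{Spectral gap in small corners}

In this appendix we verify the remaining claim of Example~\ref{ex:vaes}. It is the reason for choosing a base space with infinitely many atoms.

\begin{Lemma}\label{lem:appendix}
The factor $\aM$ of Example~{\rm\ref{ex:vaes}} is uniformly full, with $\ell=3$.
\end{Lemma}

\begin{proof}
Denote the canonical unitaries by $\lambda_{(v,h)}$, and put $\lambda_h:=\lambda_{(0,h)}$. Let $H\subseteq\SL_2(\Z)$ be a free subgroup with basis $h_1,h_2$. Fix an orthonormal basis of $L^2(X_0)$ containing the constant function~$1$. Then $L^2(\aM)$ has an orthonormal basis of vectors $\chi\lambda_{(v,h)}$, where $\chi$ is a product of nonconstant basis functions of the coordinates in a finite set $J\subseteq\Q^2$. Conjugation by $H$ permutes these vectors up to phases.

The stabilizer of the line through $\chi\lambda_{(v,h)}$ preserves $J$, fixes $v$, and commutes with $h$. It is therefore amenable unless $J\subseteq\{0\}$, $v=0$ and $h=\pm1$. The exceptional vectors span $L^2(\aM_0)$, where $\aM_0$ is the abelian algebra generated by $\lambda_{-1}$ and the functions of the coordinate~$0$. On the orthogonal complement, $H$ acts by a sum of representations induced from characters of amenable subgroups. This sum is weakly contained in the regular representation. As $H$ is not amenable, there is a constant $C$ such that the conditional expectation $x_0\in\aM_0$ of every $x\in\aM$ satisfies
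\begin{equation}\label{eq:A1}
\norm{x-x_0}_2\le C\big(\norm{[\lambda_{h_1},x]}_2+\norm{[\lambda_{h_2},x]}_2\big).
\end{equation}
Here and below the norm is that of $L^2(\aM)$.

Let $e$ be the indicator function of the event that the coordinate $0$ equals $n$, so that $\tau(e)=2^{-n}$. Let $f$ be a nonconstant function of the coordinate $(1,0)$ with values $\pm1$, and put $\delta:=\norm{[f,\lambda_{-1}]}_2>0$. The projection $e$ commutes with $f$ and all $\lambda_h$. For $x\in e\aM e$ we have $x_0=\tau_e(x)e+\mu e\lambda_{-1}$ with $\mu\in\C$. Independence of the coordinates gives $\norm{[f,x_0]}_2=\delta\,|\mu|\,\norm e_2$, and hence
\begin{equation}\label{eq:A2}
\delta\,\norm{x_0-\tau_e(x)e}_2=\norm{[f,x_0]}_2\le\norm{[f,x]}_2+2\norm{x-x_0}_2 .
\end{equation}
Both inequalities are unchanged when the trace is normalized on $e\aM e$. Together, \eqref{eq:A1} and \eqref{eq:A2} give \eqref{eq:gap} for the unitaries $e\lambda_{h_1}$, $e\lambda_{h_2}$, $ef$, with a constant $\kappa$ independent of~$n$.
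\end{proof}

\begin{thebibliography}{99}\small\itemsep=0pt

\bibitem{AAP} Akemann C.A., Anderson J., Pedersen G.K., Excising states of \Cs-algebras, \emph{Canad. J. Math.} \textbf{38} (1986), 1239--1260.

\bibitem{AP} Akemann C.A., Pedersen G.K., Central sequences and inner derivations of separable \Cs-algebras, \emph{Amer. J. Math.} \textbf{101} (1979), 1047--1061.

\bibitem{AW} Akemann C.A., Walter M.E., Unbounded negative definite functions, \emph{Canad. J. Math.} \textbf{33} (1981), 862--871.

\bibitem{AGZ} Anderson G.W., Guionnet A., Zeitouni O., An introduction to random matrices, Cambridge University Press, Cambridge, 2010.

\bibitem{AK} Ando H., Kirchberg E., Non-commutativity of the central sequence algebra for separable non-type~I \Cs-algebras, \emph{J. Lond. Math. Soc.} \textbf{94} (2016), 280--294, arXiv:1510.00468.

\bibitem{Bl} Blackadar B., Weak expectations and nuclear \Cs-algebras, \emph{Indiana Univ. Math. J.} \textbf{27} (1978), 1021--1026.

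\bibitem{DP} Dadarlat M., Pennig U., Connective \Cs-algebras, \emph{J. Funct. Anal.} \textbf{272} (2017), 4919--4943, arXiv:1609.09453.

\bibitem{HLS} Higson N., Lafforgue V., Skandalis G., Counterexamples to the Baum--Connes conjecture, \emph{Geom. Funct. Anal.} \textbf{12} (2002), 330--354.

\bibitem{HP} Hirshberg I., Phillips N.C., A simple nuclear \Cs-algebra with an internal asymmetry, \emph{Anal. PDE} \textbf{16} (2023), 711--745, arXiv:1909.10728.

\bibitem{HM} Hofmann K.H., Morris S.A., The structure of compact groups, 3rd ed., De Gruyter, Berlin, 2013.

\bibitem{IPP} Ioana A., Peterson J., Popa S., Amalgamated free products of weakly rigid factors and calculation of their symmetry groups, \emph{Acta Math.} \textbf{200} (2008), 85--153.

\bibitem{JP} Junge M., Pisier G., Bilinear forms on exact operator spaces and $B(H)\otimes B(H)$, \emph{Geom. Funct. Anal.} \textbf{5} (1995), 329--363.

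\bibitem{KPW} Kajiwara T., Pinzari C., Watatani Y., Jones index theory for Hilbert \Cs-bimodules and its equivalence with conjugation theory, \emph{J. Funct. Anal.} \textbf{215} (2004), 1--49.

\bibitem{Ki} Kitamura K., Classifiable \Cs-algebras have quantum symmetries, arXiv:2609.16999.

\bibitem{Lo} Loring T.A., Lifting solutions to perturbing problems in \Cs-algebras, \emph{Fields Institute Monographs}, Vol.~8, Amer. Math. Soc., Providence, RI, 1997.

\bibitem{JPh} Phillips J., Outer automorphisms of separable \Cs-algebras, \emph{J. Funct. Anal.} \textbf{70} (1987), 111--116.

\bibitem{NPh} Phillips N.C., A simple separable \Cs-algebra not isomorphic to its opposite algebra, \emph{Proc. Amer. Math. Soc.} \textbf{132} (2004), 2997--3005.

\bibitem{SW} Schwieger K., Wagner S., Part~III, Free actions of compact quantum groups on \Cs-algebras, \emph{SIGMA} \textbf{13} (2017), 062, arXiv:1701.05895.

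\bibitem{V08} Vaes S., Explicit computations of all finite index bimodules for a family of ${\rm II}_1$ factors, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} \textbf{41} (2008), 743--788, arXiv:0707.1458.

\bibitem{V09} Vaes S., Factors of type ${\rm II}_1$ without non-trivial finite index subfactors, \emph{Trans. Amer. Math. Soc.} \textbf{361} (2009), 2587--2606, arXiv:math/0610231.

\bibitem{Vo} Voiculescu D., A strengthened asymptotic freeness result for random matrices with applications to free entropy, \emph{Int. Math. Res. Not.} (1998), 41--63.

\bibitem{Wa} Wassermann S., \Cs-algebras associated with groups with Kazhdan's property~T, \emph{Ann. of Math.} \textbf{134} (1991), 423--431.

\end{thebibliography}

\end{document}
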